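\documentclass[11pt]{amsart}
\usepackage[margin=1.3in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Cr}{\operatorname{Cr}}
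\newcommand{\id}{\operatorname{id}}

\begin{document}

\title[Stable classification of quartic del Pezzo surfaces]{Stable Birational Classification of Quartic del Pezzo Surfaces in Characteristic Zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over a field of characteristic zero, two geometrically rational surfaces of degree at least four are stably birational if and only if a correspondence identifies their Chow groups of zero-cycles, preserving degrees, over every field extension. No rational point is required. If a quartic del Pezzo surface has Picard rank one and no rational point, then it is stably birational to every quartic del Pezzo surface that admits a rational map to it. We deduce a criterion for stable conjugacy of finite groups acting on these surfaces, as well as cancellation laws for products.
\end{abstract}

\maketitle

\section{Introduction}

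When are two quartic del Pezzo surfaces over a field $k$ stably birational? We give a necessary and sufficient condition for all pairs of such surfaces over all fields of characteristic zero. The condition extends to surfaces with an action of a finite group. It therefore bears on the problem of deciding when two finite subgroups of the plane Cremona group $\Cr_2(k)$ become conjugate in some $\Cr_n(k)$.

Birational equivalence of surfaces over $k$ is governed by the Sarkisov program \cite{Isk96}. The finite groups acting on quartic del Pezzo surfaces are listed in \cite{DI09} for $k=\bar k$, and J.~M.~Smith \cite{Smi23} found the maximal ones over an arbitrary field of characteristic zero. Smith also determined which groups occur on stably $k$-rational surfaces.

Work on stable birational equivalence has concentrated on the class of the plane. A.~Beauville, J.-L.~Colliot-Th\'el\`ene, J.-J.~Sansuc, and P.~Swinnerton-Dyer \cite{BCSS85} used universal torsors to construct stably rational surfaces of degree four that are not rational. The candidates in this degree were listed in \cite{KST89}. Recently, Yu.~Tschinkel and Z.~Zhang \cite{TZ26} proved that a universal torsor over a quartic del Pezzo surface is rational as soon as it has a rational point, and they concluded that all candidates with a rational point are stably rational. Their theorem is the main external ingredient here. We use it to describe every stable birational class.

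By a \emph{surface of degree $d$} we mean a smooth projective geometrically rational surface $X$ with $K_X^2=d$. A homomorphism of Galois lattices is an \emph{isomorphism modulo permutation lattices} if it is invertible up to maps that factor through permutation lattices.

\begin{thm}\label{thm:main}
Let $k$ be a field of characteristic zero, and let $X$ and $Y$ be surfaces of degree at least $4$ over $k$. The following are equivalent.
\begin{itemize}
\item[(i)] $X$ and $Y$ are stably birational over $k$.
\item[(ii)] Some cycle of dimension two on $X\times Y$ induces a degree-preserving isomorphism $\CH_0(X_F)\to\CH_0(Y_F)$ for every field $F\supseteq k$.
\item[(iii)] Some rational map $X\dashrightarrow Y$ induces a bijection $X(F)/R\to Y(F)/R$ on $R$-equivalence classes for every field $F\supseteq k$.
\item[(iv)] There are rational maps $X\dashrightarrow Y$ and $Y\dashrightarrow X$, each of which induces an isomorphism modulo permutation lattices on geometric Picard groups.
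\end{itemize}
\end{thm}

For many surfaces without points the criterion becomes much simpler. Recall that the \emph{index} of a variety is the greatest common divisor of the degrees of its closed points.

\begin{thm}\label{thm:pointless}
Let $k$ be a field of characteristic zero, and let $X$ and $Y$ be surfaces of degree $4$ over $k$. Suppose one of the following holds:
\begin{itemize}
\item[(a)] $Y$ is a del Pezzo surface of Picard rank one with $Y(k)=\emptyset$;
\item[(b)] $Y$ has index $4$.
\end{itemize}
Then $X$ and $Y$ are stably birational if and only if there is a rational map $X\dashrightarrow Y$.
\end{thm}

\begin{remark}
Two quadrics, or two Severi--Brauer varieties, with rational maps in both directions are stably birational, because each becomes rational over the function field of the other. That argument is not available here: a quartic del Pezzo surface of Picard rank one stays irrational over its own function field. Notice also that Theorem \ref{thm:pointless} asks for a map in one direction only.
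\end{remark}

Surfaces without points are unavoidable in the equivariant problem, since they arise by twisting. Theorem \ref{thm:main} applies to all finite group actions through Lemma \ref{lem:twist}, and Theorem \ref{thm:pointless} gives the following.

\begin{thm}\label{thm:groups}
Let a finite group $G$ act faithfully on quartic del Pezzo surfaces $X$ and $Y$ over a field of characteristic zero. Suppose $\Pic(Y)^G$ has rank one and some abelian subgroup of $G$ has no fixed point on $\overline{Y}$. Then the two actions are stably birational if and only if there is a $G$-equivariant rational map $X\times V\dashrightarrow Y$ for some representation $V$ of $G$.
\end{thm}

\begin{remark}
The hypothesis holds for all six maximal groups in \cite[Theorem 1.1]{Smi23}; see Remark \ref{rem:six}. When $X$ and $Y$ are $k$-rational, the actions are stably birational exactly when the two embeddings $G\hookrightarrow\Cr_2(k)$ become conjugate in some $\Cr_n(k)$.
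\end{remark}

The proof of Theorem \ref{thm:main} also handles products, and this yields cancellation laws.

\begin{thm}\label{thm:products}
Let $X$, $Y$, and $Z$ be finite products of surfaces of degree at least $4$ over a field $k$ of characteristic zero. Write $\sim$ for stable birational equivalence.
\begin{itemize}
\item[(i)] If $X^n\sim Y^n$ for some $n\geq1$, then $X\sim Y$.
\item[(ii)] If $X\times Z\sim Y\times Z$ and $Z$ has points over $k(X)$ and over $k(Y)$, then $X\sim Y$.
\end{itemize}
\end{thm}

These results are criteria, and we do not give an algorithm for testing them. We also prove nothing in degree at most three. In that range, F.~Scavia, Tschinkel, and Zhang \cite{STZ26} found universal torsors with rational points that are not retract rational. In particular, we do not settle whether every geometrically rational surface with a point and a stably permutation Picard lattice is stably rational.

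Section 2 collects the facts we need about lattices, torsors, and $R$-equivalence. In Section 3 we show that an invertible lattice which is a difference of Picard lattices of quartic surfaces must be stably permutation. Section 4 combines this with a torsor on $X\times Y$ to prove Theorem \ref{thm:main}. Sections 5, 6, and 7 contain the proofs of Theorems \ref{thm:pointless}, \ref{thm:groups}, and \ref{thm:products}, together with an example.

\section{Preliminaries}

All fields have characteristic zero. For a variety $X$ over $k$ we write $\overline X$ for the base change to $\bar k$ and $M_X$ for the Galois module $\Pic\overline X$. The group of classes of zero-cycles of degree zero is $A_0(X)$. Rational maps are not assumed to be dominant, so a rational map $X\dashrightarrow Y$ is a point of $Y(k(X))$.

\subsection{Groups and lattices}
For a finite group $G$ we use the following notation:
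\begin{itemize}
\item[-] $O_p(G)$ is the largest normal $p$-subgroup;
\item[-] $\Omega(G)$ is the Burnside ring of virtual finite $G$-sets;
\item[-] $|B^H|$ is the number of $H$-fixed points, or \emph{mark}, of $B\in\Omega(G)$;
\item[-] $[L]$ is the class of a $G$-lattice $L$ in the Grothendieck group for direct sums;
\item[-] $L_p=L\otimes\Z_p$;
\item[-] $C_n$ and $D_n$ are the cyclic and dihedral groups of orders $n$ and $2n$.
\end{itemize}
A lattice is \emph{invertible} if it is a direct summand of a permutation lattice. It is \emph{stably permutation} if its sum with some permutation lattice is a permutation lattice. Two lattices lie in the same \emph{genus} if they are isomorphic over $\Z_p$ for every $p$. The Krull--Schmidt theorem holds for $\Z_pG$-lattices.

A summand $T$ of a permutation $\Z_pG$-lattice is called \emph{$p$-permutation}. Its restriction to a $p$-subgroup is a permutation lattice. For each $p$-subgroup $P$ it has a Brauer quotient $T(P)$, which is a $p$-permutation $\F_p[N_G(P)/P]$-module. One has $\Z_p[B](P)=\F_p[B^P]$, and $T(P')=T(P)(P'/P)$ when $P$ is normal in $P'$. The Brauer characters of the modules $T(P)$ determine $T$; see \cite{Bro85} and \cite[\S5.5]{Ben91}. In particular, $\Z_p[B]$ is determined by the marks $|B^H|$ for which $H/O_p(H)$ is cyclic.

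\begin{prop}\label{prop:algebra}
Let $G$ be a finite group.
\begin{itemize}
\item[(i)] \textup{(Ritter, Segal \cite{Rit72,Seg72})} If $G$ is a $p$-group, every $\Q G$-module has the character of an element of $\Omega(G)$.
\item[(ii)] \textup{(Roiter \cite[\S31]{CR})} If $L$ and $L'$ lie in the same genus, then $L\oplus\Z G\cong L'\oplus\mathfrak a$ for some $\mathfrak a$ in the genus of $\Z G$.
\item[(iii)] \textup{(\cite[\S49]{CR})} The locally free class group of a maximal order in a simple $\Q$-algebra is the ray class group of the center, taken modulo the real places at which the algebra ramifies.
\item[(iv)] \textup{(Oliver \cite[Theorem 5]{Oli77})} Suppose $\mathfrak a$ lies in the genus of $\Z G$ and has trivial image in the locally free class group of a maximal order containing $\Z G$. Then $\mathfrak a\oplus Q\cong\Z G\oplus Q$ for some permutation lattice $Q$.
\end{itemize}
\end{prop}

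\subsection{The Picard lattice}
The geometric Picard group of a surface of degree $4$ is the lattice with basis $H,E_1,\dots,E_5$ and canonical class $K=-3H+\sum E_i$. The group of isometries fixing $K$ is $W(\mathsf D_5)=C_2^4\rtimes S_5$, of order $2^7\cdot3\cdot5$ \cite{Man86}. The subgroup $S_5$ permutes the $E_i$ and fixes $H$.

\begin{definition}
A \textbf{quartic lattice} for a finite group $\Gamma$ is this lattice, with $\Gamma$ acting through a homomorphism $\Gamma\to W(\mathsf D_5)$.
\end{definition}

If $X$ has degree $d\geq4$, then $M_X\oplus\Z^{d-4}$ is a quartic lattice for a finite quotient of $\Gal(\bar k/k)$.

Let $M$ be a quartic lattice. Let $A$ be the set of ten classes $H-E_i$ and $-K-H+E_i$, and let $\bar A$ be the set of five pairs they form. The differences $d_1,\dots,d_5$ within the pairs, together with $K$, are an orthogonal basis of $M\otimes\Z[1/2]$. The group $W(\mathsf D_5)$ acts on the $d_i$ by signed permutations with an even number of signs. Hence
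\begin{equation}\label{eq:odd}
M_p\oplus\Z_p[\bar A]\cong\Z_p\oplus\Z_p[A]\qquad\text{for odd }p.
\end{equation}
As in \cite{Smi23}, we let $c_i\in C_2^4$ be the element that fixes $d_i$ and negates the other $d_j$.

\subsection{Torsors and zero-cycles}
Let $X$ be a smooth projective geometrically rational variety. Write $S_N$ for the torus with character lattice $N$, and put $S_X=S_{M_X}$. There is an exact sequence
\begin{equation}\label{eq:torsors}
0\to H^1(k,S_N)\to H^1(X,S_N)\to\Hom_{\Gal(\bar k/k)}(N,M_X)\xrightarrow{\ \partial\ }H^2(k,S_N),
\end{equation}
functorial in $X$ and $N$ \cite[\S2]{CS87}. The homomorphism $N\to M_X$ attached to a torsor is its \emph{type}.

For $x\in X(F)$ and a type $\lambda$, there is a unique torsor $\cT(\lambda,x)$ on $X_F$ of type $\lambda$ with trivial fiber at $x$. The torsor $\cT(\id,x)$ is \emph{universal}. Torsors under tori can be evaluated on classes of zero-cycles \cite[Proposition 12]{CS77}, so their fibers at $R$-equivalent points are isomorphic. For the universal torsor, evaluation gives a homomorphism
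\[
\theta:A_0(X_F)\to H^1(F,S_X),
\]
natural in $X$. If $P$ is a permutation lattice, then $S_P$ is rational and its torsors over fields are trivial.

\begin{definition}
We say that $X$ \textbf{has stably rational torsors} if $\cT(\id,x)$ is stably $F$-rational for every $F\supseteq k$ and every $x\in X(F)$.
\end{definition}

This property passes to products. It is also a birational invariant. Indeed, for a birational morphism $b:X'\to X$ we have $M_{X'}=M_X\oplus P$ with $P$ a permutation lattice. Thus $\cT(\id,x')$ is birational to $\cT(\id,b(x'))\times S_P$. Moreover, $X'(F)\to X(F)$ is surjective because $X$ is smooth.

The next proposition assembles known results.

\begin{prop}\label{prop:known}
Let $X$ be a surface of degree at least $4$ over a field $F$.
\begin{itemize}
\item[(i)] $X$ has stably rational torsors.
\item[(ii)] $X(F)/R$ maps bijectively onto the set of classes of degree one in $\CH_0(X)$.
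\item[(iii)] If $X(F)\neq\emptyset$, then $\theta$ is injective and $A_0(X)$ is killed by a power of $2$. If moreover $F$ is finitely generated over $\Q$, then $A_0(X)$ is finite.
\end{itemize}
\end{prop}

\begin{proof}
We may assume that $X$ is minimal, and thus a del Pezzo surface or a conic bundle.

(i) A surface of degree at least $5$ with a point is rational \cite{Isk96}. In degree $4$, use \cite[Theorem 1.1]{TZ26} for del Pezzo surfaces and \cite[Theorem 1]{CSk87} for conic bundles.

(ii) Suppose $\theta(x'-x)=0$. Then $x$ and $x'$ both lift to $\cT(\id,x)$. A smooth compactification of this torsor is $R$-trivial by (i), so $x$ and $x'$ are $R$-equivalent. This gives injectivity.

For surjectivity we use two theorems. A del Pezzo surface of degree at least $4$ and index one has a rational point \cite{Cor77}. On a conic bundle over $\PP^1$ with at most five singular geometric fibers, every zero-cycle of degree one is rationally equivalent to a rational point \cite{CC79}. If $X$ has index one, it is birational to such a conic bundle: a quartic del Pezzo surface with a point is unirational, and we blow up a general point. Both $X(F)/R$ and $\CH_0(X)$ are birational invariants, so surjectivity follows.

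(iii) By (ii), every class of degree zero has the form $x'-x$, so the argument above shows that $\theta$ is injective. By \eqref{eq:odd}, multiplication by some power of $2$ on $M_X$ factors through a permutation lattice, and therefore kills $H^1(F,S_X)$. For finitely generated $F$, the image of $X(F)$ in $H^1(F,S_X)$ is finite \cite[\S2.7]{CS87}.
\end{proof}

\subsection{The birational category}
Let $\cB$ be the category obtained from smooth projective connected $k$-varieties by inverting the birational morphisms. B.~Kahn and R.~Sujatha \cite{KS07,KS15} proved that
\begin{equation}\label{eq:KS}
\Hom_{\cB}(X,Y)=Y(k(X))/R.
\end{equation}
It follows that stably birational varieties are isomorphic in $\cB$. It also follows that the product of two geometrically integral varieties is their product in $\cB$.

Every functor that inverts birational morphisms is defined on $\cB$. This applies to $X(F)/R$ and to $\CH_0(X_F)$. It applies to $M_X$ too, once homomorphisms are taken modulo those factoring through permutation lattices. This is how rational maps act in Theorem \ref{thm:main}.

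\section{Quartic Lattices}

An isomorphism in $\cB$ will only tell us that two Picard lattices differ by an invertible lattice. In general an invertible lattice need not be stably permutation. This section shows that the distinction disappears for quartic lattices. We first control the genus, and then the class group.

\begin{lem}\label{lem:burnside}
Let $G$ be a group of order $2^a$ or $2^a\cdot3$. Let $T$ be a $2$-permutation $\Z_2G$-lattice on which each element of order $3$ has at most two eigenvalues different from $1$, counted with multiplicity.
\begin{itemize}
\item[(i)] There is $B\in\Omega(G)$ with $[T]=[\Z_2[B]]$.
\item[(ii)] If $B'\in\Omega(G)$ has the same character as $T$, then $B$ can be chosen so that also $[\Z_3[B]]=[\Z_3[B']]$.
\end{itemize}
\end{lem}

\begin{proof}
If $G$ is a $2$-group, then $T$ is a permutation lattice and $\Z_3G$-lattices are determined by their characters. So assume that $3$ divides $|G|$.

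We prescribe the marks of $B$, using Dress's congruences. An integer-valued function $f$ on conjugacy classes of subgroups comes from $\Omega(G)$ if and only if
\begin{equation}\label{eq:dress}
\sum_{gH\in L/H}f(\langle g,H\rangle)\equiv0\pmod{|L/H|}
\end{equation}
for every $H$ and every Sylow subgroup $L/H$ of $N_G(H)/H$. For sufficiency, take $H$ maximal with $f(H)\neq0$. Then $|N_G(H)/H|$ divides $f(H)$, so we can subtract a multiple of $G/H$ and proceed by induction.

(i) Suppose $H/O_2(H)$ is cyclic, so that it has order $1$ or $3$. Let $\tau(H)\in\Z$ be the value of the Brauer character of $T(O_2(H))$ at a generator. We need $f(H)=\tau(H)$ for all such $H$. We take this as the definition of $f$ on $2$-subgroups.

For any other subgroup $H$, let $J(H)$ be the subgroup generated by its elements of order $3$. Fix a representative $J$ of each conjugacy class of groups arising in this way. Put $P=O_2(J)$ and $S=N_G(J)/J$. A Sylow $2$-subgroup of $J$ has index $3$, and $J$ has no quotient of order $2$, so $C=J/P$ has order $3$. The group $S$ is a $2$-group, and $N_G(J)/P\cong C\rtimes S$. Let $S_0\subseteq S$ be the centralizer of $C$.

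The subgroups $H$ with $J(H)=J$ correspond to the subgroups $H/J$ of $S$, compatibly with conjugacy. The quotient $H/O_2(H)$ is cyclic exactly when $H/J\subseteq S_0$. Splitting off the $C$-invariants gives
\[
T(P)=\F_2[U]\oplus T',
\]
where $U$ is an $S$-set and $C$ has no invariants on $T'$. By hypothesis $\dim T'=2r$ with $r\leq1$. The $2$-group $S_0$ acts $\F_4$-linearly on $T'\cong\F_4^r$, and hence trivially. Therefore
\[
\tau(H)=|U^{H/J}|-r\qquad\text{whenever }H/J\subseteq S_0.
\]
Choose any $U_J\in\Omega(S)$ with the same restriction to $S_0$ as $U-r$, and set $f(H)=|U_J^{H/J}|$ when $J(H)=J$.

We check \eqref{eq:dress}. If $L$ is a $2$-group, it holds because $T$ restricts to a permutation lattice on $L$. If $3$ divides $|H|$, it holds because all terms are marks of the single virtual set $U_{J(H)}$. In the remaining case $H$ is a $2$-group and $|L/H|=3$. The congruence then reads $\tau(H)+2\tau(L)\equiv0\pmod3$, and the left side is three times the dimension of the invariants of $L/H$ on $T(H)$. This proves (i).

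(ii) We must arrange $f(H)=|B'^H|$ whenever $H/O_3(H)$ is cyclic. For cyclic $H$ this already holds, since the characters agree. In the other cases $J(H)$ has order $3$ and $H/J(H)$ is cyclic. So take $J=C$ to be a Sylow $3$-subgroup. We need the virtual $S$-sets $U_J$ and $B'^C$ to have the same character.

Let $\psi$ be the character of $B'^C-U_J$. It vanishes on $S_0$, because $C\times\langle s\rangle$ is cyclic for $s\in S_0$. If $S=S_0$ we are done. Otherwise let $\sigma$ be the character of order $2$ with kernel $S_0$. Then $\sigma\psi=-\psi$, so an irreducible $\Q S$-module and its twist by $\sigma$ occur in $\psi$ with opposite multiplicities. Thus $\psi=(1-\sigma)\psi_1$, where $\psi_1$ is the character of a virtual $\Q S$-module. By Proposition \ref{prop:algebra}(i), $\psi_1$ is the character of some $D\in\Omega(S)$. The virtual set $D\cdot(2-[S/S_0])$ has character $\psi$ and restricts to zero on $S_0$. We add it to $U_J$.
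\end{proof}

\begin{lem}\label{lem:constituents}
Let $M$ be a quartic lattice on which $\Gamma$ acts through a group of order prime to $5$. Every irreducible summand $\rho$ of $M\otimes\Q$ has the character of an element $c(\rho)\in\Omega(\Gamma/\ker\rho)$.
\end{lem}

\begin{proof}
The orbits on $\bar A$ have size at most $4$. If $\dim\rho=4$, then $\rho$ is spanned by four of the $d_i$, and is a signed permutation representation. An irreducible finite subgroup of $\GL_n(\Q)$ with $n\leq3$ is conjugate either into the signed permutation matrices or into $S_3\times\{\pm1\}\subset\GL_2(\Q)$.

A signed permutation representation is the difference between the permutation representations on the signed basis vectors and on the coordinate axes. The plane representation of $S_3\times\{\pm1\}$ is the product of a sign character with the difference between the permutation representations on three points and on one point.
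\end{proof}

\begin{lem}\label{lem:class}
Let $G\subseteq W(\mathsf D_5)$ have order prime to $5$. Then a maximal order in $\Q G$ has trivial locally free class group.
\end{lem}

\begin{proof}
The image of $G$ in $S_5$ is intransitive, so it is conjugate into one of two subgroups. The centers of the simple factors of $\Q G$ are generated by character values, which leaves the following possibilities.
\begin{center}
\begin{tabular}{|c|c|c|}
\hline
\textbf{Image lies in} & \textbf{Element orders} & \textbf{Possible centers}\\
\hline
$S_4$ & $1,2,3,4,6,8$ & $E$ or $E(\zeta_3)$, with $E\subseteq\Q(\zeta_8)$\\
\hline
$S_3\times S_2$ & $1,2,3,4,6,12$ & subfields of $\Q(\zeta_{12})$\\
\hline
\end{tabular}
\end{center}
All these fields have class number one. The real ones are $\Q$, $\Q(\sqrt2)$, and $\Q(\sqrt3)$, and the first two also have narrow class number one. By Proposition \ref{prop:algebra}(iii), it remains to show that a factor with center $\Q(\sqrt3)$ splits at the real places.

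Such a factor can occur only in the second row, with $3$ dividing $|G|$. The preimage of $S_3\times S_2$ in $W(\mathsf D_5)$ is isomorphic to $S_4\times D_4$. Let $V_4$ be the normal Klein subgroup of the first factor. Then $G\cap V_4$ is trivial or equal to $V_4$. An irreducible character that is nontrivial on $G\cap V_4$ is induced from a $2$-subgroup of exponent at most $4$, so its values lie in $\Q(i)$.

Our character therefore comes from a subgroup of $S_3\times D_4$ containing an element of order $12$. These subgroups are
\[
C_{12},\quad S_3\times C_4,\quad C_3\times D_4,\quad D_{12},\quad S_3\times D_4.
\]
Only $D_{12}$ has a character with field $\Q(\sqrt3)$, and all representations of a dihedral group are real.
\end{proof}

\begin{thm}\label{thm:lattice}
Let $\Gamma$ be a finite group and $I$ an invertible $\Gamma$-lattice. Suppose
\[
[I]=[\Z[B_0]]+\sum_i\varepsilon_i[M_i]
\]
with $B_0\in\Omega(\Gamma)$, signs $\varepsilon_i=\pm1$, and quartic lattices $M_i$. Then $I$ is stably permutation.
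\end{thm}

\begin{proof}
Let $G_i\subseteq W(\mathsf D_5)$ be the group through which $\Gamma$ acts on $M_i$. Write $(M_i)_2=N_i\oplus T_i$, where $T_i$ is $2$-permutation and $N_i$ has no nonzero $2$-permutation summand. The Krull--Schmidt theorem gives
\begin{equation}\label{eq:cores}
\sum_i\varepsilon_i[N_i]=0.
\end{equation}
We distinguish three kinds of lattices $M_i$.

\medskip
\noindent\emph{Case 1: $5$ divides $|G_i|$ and $C_2^4\not\subseteq G_i$.} An element of order $5$ acts irreducibly on $C_2^4$, so $G_i\cap C_2^4$ is trivial. We claim that $H^1(G_i,C_2^4)=0$. This is clear if $G_i$ has a normal subgroup of order $5$. For $A_5$ the module $C_2^4$ is projective, and the case of $S_5$ follows by inflation and restriction. Thus $G_i$ is conjugate into the subgroup $S_5$ of $W(\mathsf D_5)$, and $M_i$ is a permutation lattice. We absorb these lattices into $B_0$.

\medskip
\noindent\emph{Case 2: $5$ divides $|G_i|$ and $C_2^4\subseteq G_i$.} Here $M_i\otimes\Q=\Q K\oplus V_i$. The representation $V_i$ is absolutely irreducible, and remains so modulo every odd prime, since it consists of five distinct characters of $C_2^4$ that are permuted transitively. The projection $x\mapsto\frac14(x\cdot K)K$ is not $2$-integral, so $(M_i)_2$ is indecomposable. It is not $2$-permutation, because $c_1$ has trace $-2$.

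By \eqref{eq:cores} and a comparison of ranks, the lattices of this kind fall into pairs $M_i,M_j$ with opposite signs and $(M_i)_2\cong(M_j)_2$. Such a pair has $V_i\cong V_j$. For odd $p$, all $\Gamma$-stable lattices in $V_i\otimes\Q_p$ are homothetic. Hence $M_i$ and $M_j$ lie in the same genus. We put $B_i=0$ in this case.

\medskip
\noindent\emph{Case 3: $5$ does not divide $|G_i|$.} An element of order $3$ in $W(\mathsf D_5)$ is conjugate to a $3$-cycle, so Lemma \ref{lem:burnside} applies to $T_i$. Let $m_i=1+[A]-[\bar A]\in\Omega(G_i)$, which has the character of $M_i$. By Lemma \ref{lem:burnside}(i), the character of $N_i$ is an integral combination $\sum_\rho n_{i\rho}\,\rho$ of irreducible $\Q\Gamma$-modules, each of which occurs in $M_i\otimes\Q$.

Fix one element $c(\rho)$ for each $\rho$ by Lemma \ref{lem:constituents}, independently of $i$. Apply Lemma \ref{lem:burnside}(ii) with $B'=m_i-\sum_\rho n_{i\rho}c(\rho)$, and call the result $B_i\in\Omega(G_i)$. Then
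\[
[(M_i)_p]-[\Z_p[B_i]]=
\begin{cases}
[N_i], & p=2,\\
\sum_\rho n_{i\rho}[\Z_p[c(\rho)]], & p\text{ odd}.
\end{cases}
\]
For $p=3$ this uses \eqref{eq:odd}. For $p\geq5$ it is an equality of characters, since $p$ does not divide $|G_i|$. The lattices of Case 2 cancel in \eqref{eq:cores}, so the signed sum of these expressions over Case 3 vanishes for every $p$.

\medskip
Now put $B=B_0+\sum\varepsilon_iB_i$, and write $B=B^+-B^-$ with $\Gamma$-sets $B^\pm$. We have shown that $I\oplus\Z[B^-]$ and $\Z[B^+]$ lie in the same genus. By Proposition \ref{prop:algebra}(ii),
\begin{equation}\label{eq:roiter}
I\oplus\Z[B^-]\oplus\Z\Gamma\cong\Z[B^+]\oplus\mathfrak a
\end{equation}
for some $\mathfrak a$ in the genus of $\Z\Gamma$. It follows that
\[
[\mathfrak a]-[\Z\Gamma]=\sum_i\varepsilon_i\bigl([M_i]-[\Z[B_i]]\bigr).
\]

Let $\mathfrak M$ be a simple factor of a maximal order containing $\Z\Gamma$. The additive functor $L\mapsto(\mathfrak M\otimes_{\Z\Gamma}L)/\text{torsion}$ kills every term on the right, with two possible exceptions. Either $\mathfrak M\otimes\Q$ is a factor of $\Q G_i$ for some $i$ in Case 3, or it is $\Q$ or $\End_\Q(V_i)$ for some $i$ in Case 2. In both exceptions the class group of $\mathfrak M$ is trivial, by Lemma \ref{lem:class} and Proposition \ref{prop:algebra}(iii). So $\mathfrak a$ has trivial class over every $\mathfrak M$. By Proposition \ref{prop:algebra}(iv), $\mathfrak a$ is stably permutation. By \eqref{eq:roiter}, so is $I$.
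\end{proof}

\section{Stable Birational Equivalence}

The method of \cite{BCSS85} compares a surface with a point by means of a universal torsor. We replace that torsor by one on $X\times Y$, which exists even when $X$ and $Y$ have no universal torsors over $k$.

\begin{lem}\label{lem:difference}
Let $Y$ be a smooth projective geometrically rational variety over $k$. There is an $S_Y$-torsor $\mathcal D$ on $Y\times Y$ of type $p_2^*-p_1^*$ whose restriction to the diagonal is trivial.
\end{lem}

\begin{proof}
By functoriality of \eqref{eq:torsors}, both $\partial(p_1^*)$ and $\partial(p_2^*)$ equal $\partial(\id)$. So a torsor of type $p_2^*-p_1^*$ exists. Its restriction to the diagonal has type zero, and thus comes from $H^1(k,S_Y)$. We subtract this constant class.
\end{proof}

\begin{thm}\label{thm:core}
Let $X$ and $Y$ be finite products of surfaces of degree at least $4$ over $k$. If $X$ and $Y$ are isomorphic in $\cB$, then they are stably birational.
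\end{thm}

\begin{proof}
By \eqref{eq:KS}, the isomorphism is represented by a morphism $f:X'\to Y$, where $X'\to X$ is a birational morphism of smooth projective varieties. Both $X'$ and $Y$ have stably rational torsors by Proposition \ref{prop:known}. Let
\[
\mathcal Z=(f\times\id)^*\mathcal D\longrightarrow X'\times Y.
\]
This is a geometrically integral variety. It suffices to show that both of its projections have stably rational generic fibers.

The generic fiber of $\mathcal Z\to X'$ is a torsor of type $\id$ on $Y_{k(X)}$. It is trivial at the point $f\in Y(k(X))$, because $\mathcal D$ is trivial on the diagonal. So it is stably rational.

Now put $F=k(Y)$, and let $\eta\in Y(F)$ be the generic point. Since $f$ is invertible in $\cB$, there is a point $x\in X'(F)$ such that $f(x)$ is $R$-equivalent to $\eta$. The fiber of $\mathcal D$ at $(f(x),\eta)$ is then trivial. Therefore the generic fiber of $\mathcal Z\to Y$ is the torsor $\cT(\varphi,x)$ on $X'_F$, where $\varphi=-f^*:M_Y\to M_{X'}$.

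The map $\varphi$ is an isomorphism modulo permutation lattices. In particular $\id-\varphi\psi=\pi\iota$ for some homomorphisms $\psi:M_{X'}\to M_Y$, $\iota:M_{X'}\to P$, and $\pi:P\to M_{X'}$, with $P$ a permutation lattice. So $(\varphi,\pi):M_Y\oplus P\to M_{X'}$ is a split surjection, and we may write
\[
M_Y\oplus P=M_{X'}\oplus I,\qquad(\varphi,\pi)=(\id,0).
\]
Since $(\varphi,\pi)$ is again an isomorphism modulo permutation lattices, the identity of $I$ factors through a permutation lattice. Thus $I$ is invertible. Up to permutation summands, $M_{X'}$ and $M_Y$ are sums of quartic lattices. By Theorem \ref{thm:lattice}, $I$ is stably permutation, and so the torus $S_I$ is stably rational.

Uniqueness of the torsor with given type and trivial fiber at $x$ gives
\[
\cT(\varphi,x)\times_{X'_F}\cT(\pi,x)\;\cong\;\cT(\id,x)\times S_I.
\]
The left side is birational to $\cT(\varphi,x)\times S_P$, and the right side is stably $F$-rational. Hence $\cT(\varphi,x)$ is stably $F$-rational.
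\end{proof}

The following lemma lets us recognize isomorphisms in $\cB$.

\begin{lem}\label{lem:auto}
Let $k$ be finitely generated over $\Q$, and let $X$ be a surface of degree at least $4$ over $k$. If $u\in\End_{\cB}(X)$ acts injectively or surjectively on $A_0(X_{k(X)})$, then $u$ is an automorphism.
\end{lem}

\begin{proof}
The group $A_0(X_{k(X)})$ and the monoid $\End_{\cB}(X)$ are finite, by Proposition \ref{prop:known} and \eqref{eq:KS}. Some positive power $e$ of $u$ is idempotent. It acts bijectively on $A_0(X_{k(X)})$, and hence as the identity. For the generic point $\eta$ we get
\[
\eta-e_*\eta=e_*(\eta-e_*\eta)=0.
\]
By Proposition \ref{prop:known}(ii), $e(\eta)$ is $R$-equivalent to $\eta$. This says that $e=\id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
If (i) holds, then $X$ and $Y$ are isomorphic in $\cB$. The isomorphism and its inverse are represented by rational maps, and (ii), (iii), and (iv) follow by functoriality.

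Suppose a cycle $\alpha$ satisfies (ii). Its restriction to the generic fiber over $X$ is a zero-cycle of degree one on $Y_{k(X)}$. By Proposition \ref{prop:known}(ii), this is rationally equivalent to a point, that is, to a rational map $f:X\dashrightarrow Y$. The difference between $\alpha$ and the graph of $f$ is rationally equivalent to a cycle that does not dominate $X$. Such a cycle acts trivially on $\CH_0(X_F)$, by the moving lemma. So $f_*=\alpha_*$, and Proposition \ref{prop:known}(ii) gives (iii).

If $f$ satisfies (iii), then it is an isomorphism in $\cB$ by \eqref{eq:KS} and Yoneda's lemma. Theorem \ref{thm:core} gives (i).

Finally, suppose $f$ and $g$ satisfy (iv). The maps descend to a finitely generated subfield, and so does a finite Galois extension splitting all lattices involved. We may therefore assume that $k$ is finitely generated. The endomorphism $gf$ acts bijectively on $H^1(k(X),S_X)$, since maps factoring through permutation lattices act as zero. By Proposition \ref{prop:known}(iii) and Lemma \ref{lem:auto}, $gf$ is an automorphism in $\cB$. The same holds for $fg$. So $f$ is an isomorphism, and Theorem \ref{thm:core} gives (i).
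\end{proof}

\begin{cor}\label{cor:odd}
Let $X$ and $Y$ be surfaces of degree at least $4$ over $k$. If there are dominant rational maps $f:X\dashrightarrow Y$ and $g:Y\dashrightarrow X$ of odd degree, then $X$ and $Y$ are stably birational.
\end{cor}

\begin{proof}
We may assume that $k$ is finitely generated. Resolve $gf$ to a morphism $h:X'\to X$ of odd degree $d$. Then $h_*h^*$ is multiplication by $d$ on $A_0(X_{k(X)})$, which is a $2$-group. So $gf$ acts surjectively, and is an automorphism by Lemma \ref{lem:auto}. The same holds for $fg$, and Theorem \ref{thm:core} applies.
\end{proof}

\section{Surfaces Without Points}

We next show that the parity condition in Corollary \ref{cor:odd} is often automatic. The argument is a simple case of the degree formula for the indices of H.~Esnault, M.~Levine, and O.~Wittenberg \cite{ELW15}. Euler characteristics are taken over $k$.

\begin{definition}
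A surface $Y$ is \textbf{even} if $\chi(Y,\mathcal F)$ is even for every coherent sheaf $\mathcal F$ supported in dimension at most one.
\end{definition}

By d\'evissage, it is enough to test the structure sheaves of closed points and of integral curves on $Y$. The curves may be replaced by their normalizations.

\begin{lem}\label{lem:even}
A surface $Y$ satisfying \textup{(a)} or \textup{(b)} of Theorem \ref{thm:pointless} is even.
\end{lem}

\begin{proof}
(a) Since $K_Y^2=4$, a closed point of odd degree would give a zero-cycle of degree one. By Proposition \ref{prop:known}(ii), it would then give a rational point. So closed points have even degree. The class $K_Y$ is primitive, so it generates $\Pic Y$. A curve $C\in|-nK_Y|$ has $\chi(\cO_C)=-2n(n-1)$.

(b) Closed points have degree divisible by $4$. If $C$ is the normalization of a curve on $Y$, then $2\chi(\cO_C)=-\deg K_C$ is the degree of a zero-cycle on $Y$. So it is divisible by $4$.
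\end{proof}

\begin{lem}\label{lem:degree}
Let $f:X\dashrightarrow Y$ be a rational map of smooth projective geometrically rational surfaces, and suppose $Y$ is even. Then $f$ is dominant of odd degree, and $X$ is even.
\end{lem}

\begin{proof}
Blow up closed points of $X$ to obtain a morphism $h:X'\to Y$. Let $d$ be its degree, with $d=0$ if $h$ is not dominant. In the Grothendieck group of coherent sheaves on $Y$, the class $[Rh_*\cO_{X'}]-d[\cO_Y]$ is a combination of sheaves supported in dimension at most one. Hence
\[
1=\chi(\cO_{X'})\equiv d\,\chi(\cO_Y)=d\pmod 2.
\]
Now let $C$ be a closed point of $X$, or the normalization of a curve on $X$. The map $C\to X$ lifts to $X'$, and so gives a morphism $j:C\to Y$. Then $\chi(\cO_C)=\chi(Y,Rj_*\cO_C)$ is even.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pointless}]
A stable birational equivalence gives a rational map by \eqref{eq:KS}. Conversely, let $f:X\dashrightarrow Y$ be a rational map. By Lemmas \ref{lem:even} and \ref{lem:degree}, $f$ has odd degree and $X$ is even.

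The generic fiber of $f$ is a closed point of odd degree on $X_{k(Y)}$. Since $K_X^2=4$, this surface has index one. By Proposition \ref{prop:known}(ii) it has a rational point, which is a rational map $g:Y\dashrightarrow X$. Lemma \ref{lem:degree} shows that $g$ also has odd degree, and Corollary \ref{cor:odd} finishes the proof.
\end{proof}

\section{Automorphisms}

Faithful actions of a finite group $G$ on surfaces $X$ and $Y$ are \emph{stably birational} if $X\times\PP^n$ and $Y\times\PP^n$ are $G$-equivariantly birational for some $n$. Here $G$ acts trivially on $\PP^n$.

Fix a faithful representation $V$ of $G$ over $k$, and put $k_G=k(V)^G$. Let ${}^\tau X$ be the twist of $X$ by the $G$-torsor $\operatorname{Spec}k(V)\to\operatorname{Spec}k_G$. It is a surface over $k_G$ of the same degree as $X$. The absolute Galois group of $k_G$ acts on its geometric Picard group through a surjection onto $G\times\Gal(\bar k/k)$. Rational maps ${}^\tau X\dashrightarrow{}^\tau Y$ over $k_G$ correspond to $G$-equivariant rational maps $X\times V\dashrightarrow Y$. The following is standard; compare \cite{DR15}.

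\begin{lem}\label{lem:twist}
The actions on $X$ and $Y$ are stably birational if and only if ${}^\tau X$ and ${}^\tau Y$ are stably birational over $k_G$.
\end{lem}

\begin{proof}
An equivariant birational map can be twisted, which gives one direction. In the other direction we obtain an equivariant birational map between $X\times V\times\PP^n$ and $Y\times V\times\PP^n$. By the no-name lemma, $X\times V$ is equivariantly birational to $X\times\mathbb A^{\dim V}$ with trivial action on the second factor. The same holds for $Y$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:groups}]
We may enlarge $V$ so that it is faithful. The del Pezzo surface ${}^\tau Y$ has Picard rank one. A $k_G$-point of ${}^\tau Y$ would be an equivariant rational map $V\dashrightarrow Y$. The origin of $V$ is a smooth fixed point, so every abelian subgroup of $G$ would fix a point of $\overline Y$, by the going down theorem of Koll\'ar and Szab\'o \cite[Proposition A.2]{RY00}. Thus ${}^\tau Y(k_G)=\emptyset$. Now combine Theorem \ref{thm:pointless}(a) with Lemma \ref{lem:twist}.
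\end{proof}

\begin{remark}\label{rem:six}
The maximal groups of \cite{Smi23} are
\[
C_2^4\rtimes C_4,\quad C_2^4\rtimes S_3,\quad C_2^4\rtimes D_5,\quad C_2^4\rtimes C_2,\quad C_2^3\rtimes S_3,\quad C_2^3\cdot S_3.
\]
Each contains $\langle c_1,c_2,c_3\rangle\cong C_2^3$. Every $d_i$ is negated by an element of this subgroup, so its invariants in the Picard group have rank one. It has no fixed point, because it does not embed in $\GL_2(\bar k)$. So Theorem \ref{thm:groups} applies to all six groups.
\end{remark}

The next example shows that, even without fixed points, stable conjugacy in degree four is coarser than conjugacy.

\begin{example}[$C_2^4$]
Let $k=\C$ and let $E$ be an elliptic curve. Consider the minimal resolution of the quotient of $E\times\PP^1$ by $(p,z)\mapsto(-p,-z)$. It is fibered over $E/{\pm1}$, and its four singular fibers are chains with self-intersections $-2,-1,-2$. Contracting the four middle curves gives a conic bundle $X_E$ of degree $4$. The group
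\[
G=E[2]\times\{z\mapsto\pm z^{\pm1}\}\cong C_2^4
\]
acts faithfully on $X_E$. It has no fixed point, so ${}^\tau X_E$ has no rational point.

An isogeny $E\to E'$ of odd degree identifies $E[2]$ with $E'[2]$, and the dual isogeny induces the inverse identification. We obtain $G$-equivariant maps of odd degree in both directions between $X_E$ and $X_{E'}$. By Corollary \ref{cor:odd} and Lemma \ref{lem:twist}, the two actions are stably birational.

On the other hand, each of the involutions $z\mapsto\pm z^{-1}$ fixes a copy of $E$ in $X_E$. The other nontrivial elements of $G$ fix only points and rational curves. So the conjugacy class of $G$ in $\Cr_2(\C)$ determines $E$. For $\omega$ in the upper half-plane, the curves $\C/(\Z+3^n\omega\Z)$ with $n\geq0$ therefore give infinitely many conjugacy classes of subgroups $C_2^4\subset\Cr_2(\C)$, all of which are stably conjugate.
\end{example}

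\section{Products}

Over a finitely generated field, Theorem \ref{thm:core} turns stable birational equivalence into isomorphism in a category with finite sets of morphisms. In such a category we can use a counting argument of L.~Lov\'asz \cite{Lov72}.

\begin{proof}[Proof of Theorem \ref{thm:products}]
The hypotheses descend to a finitely generated subfield, so assume that $k$ is finitely generated. Let $\mathcal A$ be the full subcategory of $\cB$ with objects $X$ and $Y$. For a product $W$ of surfaces of degree at least $4$, let $h_W=\Hom_{\cB}(-,W)$, viewed as a presheaf on $\mathcal A$. It takes finite values, by \eqref{eq:KS} and Proposition \ref{prop:known}. Moreover $h_{W\times W'}=h_W\times h_{W'}$.

We claim that $|\Hom(U,h_X)|=|\Hom(U,h_Y)|$ for every presheaf $U$ of finite sets on $\mathcal A$. In (i), the $n$th powers of these numbers agree. In (ii), they agree after multiplication by $|\Hom(U,h_Z)|$. If this last number is zero, then both are zero, since $h_X$ and $h_Y$ map to $h_Z$.

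Every map out of $U$ factors uniquely as a quotient followed by an injection. By induction on the size of $U$, the numbers of injections $U\to h_X$ and $U\to h_Y$ are also equal. Taking $U=h_X$ and $U=h_Y$ gives injections in both directions, so $h_X\cong h_Y$. By Yoneda's lemma, $X\cong Y$ in $\cB$. Theorem \ref{thm:core} completes the proof.
\end{proof}

\begin{remark}
Some hypothesis on $Z$ is needed in (ii). If $Z$ is the product of $\PP^1$ and a conic without points, then $Z\times Z\sim\PP^2\times Z$, although $Z\not\sim\PP^2$. J.~Koll\'ar \cite{Kol05} determined all relations among products of conics in the Grothendieck ring of varieties, where they produce zero divisors.
\end{remark}

\begin{cor}
Let $\mathbb L$ be the class of the affine line in $K_0(\mathrm{Var}_k)$. The surfaces of degree at least $4$ with a $k$-point generate an integral domain inside $K_0(\mathrm{Var}_k)/(\mathbb L)$.
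\end{cor}

\begin{proof}
The quotient is the free abelian group on the stable birational classes of smooth projective connected varieties \cite{LL03,Bit04}. The subring in question is therefore the monoid ring of the commutative monoid generated by these surfaces. By Theorem \ref{thm:products}, that monoid embeds in a torsion-free abelian group.
\end{proof}

\end{document}
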